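\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{claim}{Claim}

\theoremstyle{remark}
\newtheorem{step}{\it Step}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lat}[1]{\langle #1\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\length}{\operatorname{length}}

\begin{document}

\title[Singular $K3$ surfaces over $\Q$]
{Singular $K3$ surfaces over the rational numbers\\
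and descent to the field of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $439$ singular $K3$ surfaces with primitive transcendental
lattice are defined over $\Q$, and that there are no others under the
generalized Riemann hypothesis (Theorem~1.1). This follows from a theorem on
descent to the field of moduli (Theorem~1.2). We also determine,
unconditionally, the primes that divide the transcendental lattice of some
singular $K3$ surface over $\Q$ (Theorem~1.3).
\end{abstract}
\maketitle

\section{Introduction}
A complex $K3$ surface is called {\em singular\/} if its Picard number is
$20$. Every such surface is defined over a number field~\cite{SI}, and by a
theorem of Shafarevich~\cite{Shafarevich} only finitely many of them are
defined over $\Q$. It is an open problem to say which ones these are
(see~\cite{Schutt1, ES}). We solve this problem for the surfaces whose
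transcendental lattice is primitive, up to the classical question of whether
the list of discriminants with one class in each genus is complete. For the
other surfaces, we find the primes by which the transcendental lattice can be
divisible.
\par\medskip
Let $X$ be a singular $K3$ surface, with N\'eron--Severi lattice $N_X$ and
transcendental lattice $T_X$. We write a Gram matrix of $T_X$ as
$$
\begin{pmatrix} 2a & b\\ b & 2c\end{pmatrix},
$$
and put $d_X:=b^2-4ac$ and $m_X:=\gcd(a,b,c)$. The lattice $T_X$ is
{\em primitive\/} if $m_X=1$. The surfaces with $m_X=1$ and $d_X=d$ correspond
bijectively to the elements of the class group $\Cl(d)$. We say that $X$ is
{\em defined over\/} a subfield $k$ of $\C$ if $X\cong Y\otimes_k\C$ for some
surface $Y$ over $k$.

\begin{theorem}\label{thm:Q}
Let $X$ be a singular $K3$ surface with $m_X=1$. If $d_X$ is one of the $101$
discriminants in Table~{\rm 1}, then $X$ is defined over $\Q$. Conversely, if
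$X$ is defined over $\Q$, then $\Cl(d_X)$ is killed by $2$.
\end{theorem}

Under the generalized Riemann hypothesis, Table~1 contains every negative
discriminant whose class group is killed by $2$
(Weinberger~\cite{Weinberger}; see also Kani~\cite{Kani}). Under this
hypothesis, exactly $439$ singular $K3$ surfaces with primitive transcendental
lattice are therefore defined over $\Q$.
\par\medskip
The {\em field of moduli\/} $M_X$ is the fixed field of the group of all
$\sigma\in\Aut(\C)$ with $X^\sigma\cong X$. It lies in every field over which
$X$ is defined. Theorem~\ref{thm:Q} is deduced from the first part of the next
result.

\begin{theorem}\label{thm:moduli}
Let $X$ be a singular $K3$ surface with $m_X=1$, and let $t$ be the number of
odd primes dividing $d_X$.
\begin{enumerate}
\item If $t\le 7$, or if $d_X$ is odd and $t\le 10$, then $X$ is defined over
$M_X$.
\item If $t\ge 21$, then $X$ is not defined over $M_X$. There are also
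surfaces with $m_X=1$, $d_X$ odd and $t=11$ that are not defined over $M_X$.
\end{enumerate}
\end{theorem}

Thus the bound $10$ for odd discriminants is sharp. Our last result concerns
arbitrary singular $K3$ surfaces.

\begin{theorem}\label{thm:primes}
A prime $\ell$ divides $m_X$ for some singular $K3$ surface $X$ defined over
$\Q$ if and only if $\ell\le 113$ and $\ell\ne 71, 73, 89$.
\end{theorem}

For instance, the surface with $a=b=c=113$, of discriminant $-38307$, is
defined over $\Q$. We do not obtain the full list of the surfaces over $\Q$
with $m_X>1$, and our proofs do not give equations.
\par\medskip
The conjugates of a singular $K3$ surface were determined by
Shimada~\cite{Shimada} and Sch\"utt~\cite{Schutt1}, and the field $M_X$ was
studied by Laface~\cite{Laface}. Sch\"utt~\cite{Schutt1} showed that $X$ is
defined over the ring class field of discriminant $d_X$. The $13$ surfaces of
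class number one are known to be defined over $\Q$ (see~\cite{Schutt2}). The
closest earlier result to Theorem~\ref{thm:Q} is due to Elkies and
Sch\"utt~\cite{ES}. By finding explicit equations, they obtained at least one
singular $K3$ surface over $\Q$ for each of the $65$ fields $\Q(\sqrt d)$ that
occur in Table~1. Shafarevich's theorem shows that descent to $M_X$ can fail
when $m_X$ is large, but it does not decide the case $m_X=1$.

Descent of $K3$ surfaces with complex multiplication to fields that contain
the CM field was investigated by Taelman~\cite{Taelman} and
Valloni~\cite{Valloni2}. Our criterion, Proposition~\ref{prop:descent}, is of
the same kind. The main work here is to construct the finite groups of
isometries of $N_X$ that it requires. For this we use equivariant gluing and
ideal lattices, as developed by Bayer-Fluckiger~\cite{Bayer},
McMullen~\cite{McMullen}, and Bayer-Fluckiger and Taelman~\cite{BT}.

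\section{Preliminaries}
\subsection{Finite quadratic forms}\label{subsec:forms}
By a {\em form\/} we mean a finite abelian group $A$ with a non-degenerate
quadratic form $q:A\to\Q/2\Z$. Its bilinear form $b:A\times A\to\Q/\Z$
satisfies $q(x+y)=q(x)+q(y)+2b(x,y)$. We write $A_p$ for the $p$-part of $A$,
$-A$ for $(A,-q)$, and $\length(A)$ for the minimal number of generators.
The symbol $[a/n]$ stands for a cyclic form of order $n$ with a generator $x$
such that $q(x)=a/n$. The lattice of rank one with Gram matrix $(n)$ is denoted
by $\lat{n}$, and $L(n)$ is the lattice $L$ with its pairing multiplied by $n$.

Every form is the discriminant form $D_L=L^\vee/L$ of an even lattice $L$. If
$L$ has signature $(s_+,s_-)$, then $\sign(D_L):=s_+-s_-\in\Z/8\Z$ depends only
on $D_L$. We shall use the following standard facts
(see~\cite[\S1]{Nikulin}), in which $p$ is an odd prime.
\begin{enumerate}
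\item[$(F1)$] A cyclic group of order $p^j>1$ carries two forms up to
isomorphism, which differ by a quadratic non-residue. Their isometry groups are
$\{\pm1\}$. If $j=1$, their signatures differ by $4$.
\item[$(F2)$] We have $\sign[\pm1/2]=\pm1$, and $\sign[a/4]=a$ for odd $a$.
If $p\equiv3\bmod 4$, the $p$-part of $D_{\lat{\pm2p}}$ has signature $\pm2$.
\item[$(F3)$] The group $\F_p^2$ carries two forms. The hyperbolic one has
signature $0$, and the anisotropic one has signature $4$. Their isometry groups
are dihedral, with cyclic groups of rotations of order $p-1$ and $p+1$,
respectively.
\end{enumerate}

Let a finite group $\Gamma$ act on a form $A$ by isometries. A
{\em reduction\/} of $A$ is a form $H^\perp/H$, with the induced action, where
$H$ is a $\Gamma$-stable subgroup on which $q$ vanishes. A reduction of a
reduction of $A$ is a reduction of $A$. Reduction preserves the signature, and
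divides the order by a square.

\begin{lemma}[Nikulin~\cite{Nikulin} Proposition~1.4.1, Corollary~1.10.2,
Theorem~1.14.2]\label{lem:Nikulin}
{\rm (1)} If $\Gamma$ acts on an even lattice $L$, then every reduction of
$D_L$ is the discriminant form of a $\Gamma$-stable even overlattice of $L$.

{\rm (2)} Let $A$ be a form, and let $s_+,s_-\ge0$ satisfy
$s_+-s_-\equiv\sign(A)$ and $s_++s_->\length(A)$. Then $A$ is the discriminant
form of an even lattice of signature $(s_+,s_-)$.

{\rm (3)} Let $L$ and $L'$ be indefinite even lattices of the same signature,
with $\rank(L)\ge\length(D_L)+2$. Then every isomorphism $D_{L'}\to D_L$ is
induced by an isometry $L'\to L$. \qed
\end{lemma}

The following is also well known.

\begin{lemma}\label{lem:witt}
Let $C$ be a form of signature $0$ whose order is a power of $4$, with trivial
action of $\Gamma$. Then $0$ is a reduction of $C$.
\end{lemma}
\begin{proof}
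Choose an even lattice $L$ of signature $(s,s)$ with $D_L\cong C$, and let $U$
be the even unimodular lattice of signature $(1,1)$. The spaces $L\otimes\Q$
and $U^{\oplus s}\otimes\Q$ have the same determinant modulo squares, and they
are isometric at the real place and at all odd primes. By Hilbert reciprocity
they are isometric at $2$. All maximal even lattices in a quadratic space over
$\Q_2$ are isometric~\cite[91:2]{OMeara}. Hence a maximal even overlattice of
$L$ is unimodular.
\end{proof}

\subsection{Conjugates of singular $K3$ surfaces}
Let $X$ be a singular $K3$ surface. The Hodge structure orients $T_X$, and
$X\mapsto T_X$ is a bijection from the isomorphism classes of singular $K3$
surfaces to those of oriented positive definite even lattices of rank
$2$~\cite{SI}. We put $D_X:=D_{N_X}$. The unimodular lattice $H^2(X;\Z)$
identifies $D_X$ with $-D_{T_X}$. In particular,
$$
|D_X|=|d_X|,\qquad \length(D_X)\le2,\qquad \sign(D_X)=-18 .
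$$
The group of Hodge isometries of $T_X$ is $\mu_X:=SO(T_X)$. It is cyclic of
order $2$, $4$ or $6$, and acts on $D_X$.

\begin{proposition}[Shimada~\cite{Shimada}, Sch\"utt~\cite{Schutt1}]
\label{prop:genus}
The oriented lattices $T_{X^\sigma}$, for $\sigma\in\Aut(\C)$, are exactly the
oriented lattices in the genus of $T_X$. \qed
\end{proposition}

Since the principal genus consists of the squares in the class
group~\cite[Theorem~3.15]{Cox}, it follows that
\begin{equation}\label{eq:MQ}
M_X=\Q\quad\Longleftrightarrow\quad
\text{$\Cl(d_X/m_X^2)$ is killed by $2$.}
\end{equation}

The algebra of Hodge endomorphisms of $T_X\otimes\Q$ is the field
$K:=\Q(\sqrt{d_X})$. We regard $\widehat T_X:=T_X\otimes\widehat\Z$ as a
submodule of the \'etale cohomology group $H^2(X,\widehat\Z(1))$. Each
$\sigma\in\Aut(\C)$ then induces an isometry
$\sigma_*:\widehat T_X\to\widehat T_{X^\sigma}$, which is compatible on
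discriminant groups with the natural isometry $N_X\to N_{X^\sigma}$. The main
theorem of complex multiplication reads as follows. It is needed only for our
non-existence statements.

\begin{proposition}[Rizov~\cite{Rizov}; see also Valloni~\cite{Valloni1}]
\label{prop:CM}
Let $s$ be a finite id\`ele of $K$, and let $\sigma\in\Aut(\C/K)$ induce the
Artin symbol of $s$ on $K^{\rm ab}$. Then there is a Hodge isometry
$\eta:T_X\otimes\Q\to T_{X^\sigma}\otimes\Q$ such that
$\sigma_*=\eta\circ(s/\bar s)$ on $\widehat T_X\otimes\Q$. \qed
\end{proposition}

The opposite normalization of the Artin map replaces $s$ by $s^{-1}$, and makes
no difference below.

\subsection{A criterion for descent}
We say that a subgroup $\Gamma$ of $O(D_X)$ {\em lifts\/} if there is a
homomorphism $\Gamma\to O(N_X)$ that induces the given action on $D_X$.

\begin{proposition}\label{prop:descent}
Assume that $\mu_X$ acts faithfully on $D_X$. Let $\Gamma$ be a complement of
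$\mu_X$ in $O(D_X)$, that is, a subgroup with $\mu_X\Gamma=O(D_X)$ and
$\mu_X\cap\Gamma=\{1\}$. If\/ $\Gamma$ lifts, then $X$ is defined over $M_X$.
\end{proposition}
\begin{proof}
Let $S\subset O(N_X)$ be the stabilizer of the ample cone, and $W$ the group
generated by the reflections in vectors of square $-2$. Then
$O(N_X)=\{\pm1\}\times(W\rtimes S)$; see~\cite[Chapter~8]{Huybrechts}. Let
$\Gamma'\subset S$ be the image of $\Gamma$ under the lift followed by the
projection to $S$. The group $W$ acts trivially on $D_X$, and $-1\in\mu_X$.
Hence $\Gamma'$ maps bijectively to $\mu_X\backslash O(D_X)$. Let $S_0$ be the
inverse image of $\mu_X$ in $S$. We obtain
\begin{equation}\label{eq:S}
S=S_0\,\Gamma',\qquad S_0\cap\Gamma'=\{1\}.
\end{equation}
Because $\mu_X$ acts faithfully on $D_X$, each element of $S_0$ extends
uniquely to a Hodge isometry of $H^2(X;\Z)$. By the Torelli
theorem~\cite[Chapter~7]{Huybrechts}, the action on $N_X$ gives an isomorphism
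$\Aut(X)\cong S_0$.

Let $\overline X$ be a model of $X$ over $\Qbar$. Its Picard group and its
automorphism group are those of $X$, and two conjugates of $\overline X$ are
isomorphic over $\Qbar$ if they are so over $\C$. Thus the group $\GG$ of all
automorphisms of the scheme $\overline X$ is an extension
$$
1\longrightarrow\Aut(X)\longrightarrow\GG\longrightarrow
\Gal(\Qbar/M_X)\longrightarrow1 .
$$
The action of $\GG$ on the Picard group preserves intersection numbers and
ampleness, and so defines a homomorphism $\rho:\GG\to S$. By~\eqref{eq:S}, the
subgroup $\rho^{-1}(\Gamma')$ maps isomorphically onto $\Gal(\Qbar/M_X)$. Let
$\phi:\Gal(\Qbar/M_X)\to\GG$ be the resulting section.

Choose a finite Galois extension $k$ of $M_X$ and a model $Y$ of $\overline X$
over $k$ such that $\Gal(\Qbar/k)$ acts trivially on $N_X$. The homomorphism
$\Gal(\Qbar/k)\to\GG$ given by $Y$ takes values in $\ker\rho$, and hence is the
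restriction of $\phi$. Therefore $\phi$ induces a semi-linear action of
$\Gal(k/M_X)$ on $Y$. Since $Y$ is projective, it descends to $M_X$ by Weil's
theorem~\cite{Weil}.
\end{proof}

\subsection{A criterion for lifting}
Let $C$ be a form on a $2$-group with an action of $\Gamma$, and let
$\eps:\Gamma\to\{\pm1\}$ be a character. We call $C$ {\em mild with character
$\eps$\/} in each of the following two cases:
\begin{enumerate}
\item[(a)] the action and $\eps$ are both trivial;
\item[(b)] there is $\xi\in C$ of order $2$ with $q(\xi)=1$ such that
$g\in\Gamma$ acts trivially if $\eps(g)=1$, and by
$x\mapsto x+2b(x,\xi)\,\xi$ if $\eps(g)=-1$.
\end{enumerate}
For example, let $C$ be $[v/4]$ or $[u/2]\oplus[v/4]$, with $u$ and $v$ odd,
and let $g$ act as the scalar $\eps(g)$. Then (b) holds for the generator $\xi$
of $2C$.

\begin{proposition}\label{prop:lift}
Let $\Gamma\subset O(D_X)$ act on an even lattice $P$ of signature
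$(s_+,s_-)$ with $s_+\le1$. Assume that there is a $\Gamma$-stable orthogonal
decomposition $D_P=A\oplus C_1\oplus\dots\oplus C_r$ with the following
properties.
\begin{enumerate}
\item[$(L1)$] Some reduction of $A$ is $\Gamma$-equivariantly isomorphic to
$D_X$.
\item[$(L2)$] Each $C_i$ is mild with a character $\eps_i$, and
$\eps_1\cdots\eps_r=1$.
\item[$(L3)$] Either $\rank(P)\le19$, or $(s_+,s_-)=(1,19)$ and
$|C_1|\cdots|C_r|$ is a square.
\end{enumerate}
Then $\Gamma$ lifts.
\end{proposition}
\begin{proof}
If $\rank(P)\le19$, we add copies of $\lat{\pm2}$ with trivial action until the
signature is $(1,19)$, and replace one of them by $\lat{\pm4}$ if necessary.
So we may assume that the second alternative in $(L3)$ holds.

Put $C:=\bigoplus C_i$, and let $I$ be the set of indices with $\eps_i\ne1$.
For $i\in I$, let $\xi_i\in C_i$ be as in (b). The sums of an even number of
the $\xi_i$ form a $\Gamma$-stable subgroup $H$ on which $q$ vanishes. For
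$x\in H^\perp$, the value $\beta:=2b(x,\xi_i)\in\Z/2\Z$ is independent of
$i\in I$. For $g\in\Gamma$ we have
$$
gx-x=\beta\sum_{\eps_i(g)=-1}\xi_i ,
$$
and this lies in $H$ by $(L2)$. Hence $\Gamma$ acts trivially on the reduction
$H^\perp/H$ of $C$. Its order is a square, and its signature is
$\sign(D_P)-\sign(D_X)=0$. By Lemma~\ref{lem:witt} it has $0$ as a reduction.
Consequently $D_X$ is a reduction of $D_P$. By Lemma~\ref{lem:Nikulin}~(1)
and~(3), the corresponding overlattice of $P$ is isometric to $N_X$, in such a
way that $\Gamma$ acts on $D_X$ as prescribed.
\end{proof}

We record a reduction that will be used twice. Let $u$, $v$ and $v'$ be odd
integers with $v+v'\equiv2u\bmod8$, and let $H$ be the subgroup of
$[v/4]\oplus[v'/4]$ generated by $(2,2)$. Then
\begin{equation}\label{eq:swap}
H^\perp/H\cong[u/2]\oplus[u/2],
\end{equation}
with orthogonal generators $(1,1)$ and $(1,-1)$. Changing the sign of either
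coordinate interchanges these generators.

\section{Surfaces with primitive transcendental lattice}
We begin with the lattices that serve as summands of $P$.

\begin{lemma}\label{lem:odd}
Let $A$ be a cyclic form whose order $r$ is a power of an odd prime $p$. There
is a negative definite even lattice $L[A]$ of rank $2$ whose discriminant form
is $A\oplus[u/2]\oplus[v/4]$ for some odd $u$ and $v$.
\end{lemma}
\begin{proof}
By Dirichlet's theorem, there is a prime $\pi\ne p$ with any prescribed value of
$(\frac\pi p)$ such that $\pi\equiv1\bmod8$ if $(\frac\pi r)=1$, and
$\pi\equiv5\bmod8$ otherwise. Then
$(\frac{-2r}{\pi})=(\frac2\pi)(\frac\pi r)=1$, so that $\pi\gamma-\beta^2=2r$
for some integers $\beta$ and $\gamma$. The lattice with Gram matrix
$$
-2\begin{pmatrix}\pi&\beta\\ \beta&\gamma\end{pmatrix}
$$
has determinant $8r$, and over $\Z[1/\pi]$ it is isometric to
$\lat{-2\pi}\oplus\lat{-4r\pi}$. The $2$-part of its discriminant form is
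therefore as stated. By $(F1)$, one of the two values of $(\frac\pi p)$ makes
the $p$-part isomorphic to $A$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $B=[u/2]\oplus[v/2^k]$, where $u$ and $v$ are odd and $k\ge1$. There are a
subgroup $E\subset O(B)$ of order at most $2$ with $O(B)=\{\pm1\}E$, and an
action of $E$ on an even lattice $Q$ of signature $(1,s)$ with $s\le3$, such
that $D_Q$ is the orthogonal sum of mild forms and a form that has $B$ as a
reduction.
\end{lemma}
\begin{proof}
If $k=1$, then $O(B)$ is trivial unless $u\equiv v\bmod4$, in which case it is
generated by the interchange of the summands. Let $k\ge2$, and let $x$ and $y$
be the generators of the two summands. Since $y^\perp=\{0,x\}$, an isometry is
determined by the image $\alpha y+\beta x$ of $y$. Here $\alpha$ is odd,
$\beta\in\{0,1\}$, and
$$
v(\alpha^2-1)+2^{k-1}\beta u\equiv0\bmod 2^{k+1}.
$$
For each $\beta$ this determines $\alpha\bmod2^k$ up to sign, and $\beta=1$
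requires $k\ge4$. So $O(B)=\{\pm1\}$ for $k=2,3$, and $|O(B)|\le4$ for $k\ge4$.

Put $Q_j:=\lat{2^j}\oplus\lat{-2^j}$, always with trivial action. Every odd
integer $v'$ is a difference of two squares, and hence $[v'/2^j]$ is an
orthogonal summand of $D_{Q_j}$. Its complement is mild. We distinguish three
cases.

Assume that $k=2$ or $3$, or that $k=1$ and $u\not\equiv v\bmod4$. We take
$E=\{1\}$ and $Q=Q_k\oplus\lat{-2}\oplus\lat{-4}$. The elements $(1,0)$ and
$(1,2)$ of $[-1/2]\oplus[-1/4]$ span $[-1/2]$ and $[1/2]$, respectively. Hence
$B$ is an orthogonal summand of $D_Q$.

Assume that $k=1$ and $u\equiv v\bmod4$. We take $E=O(B)$ and
$Q=\lat{-4}\oplus Q_2$, where the generator of $E$ acts on $\lat{-4}$ by $-1$.
By~\eqref{eq:swap}, $B$ is a reduction of the summand
$[-1/4]\oplus[(2u+1)/4]$ of $D_Q$.

Assume that $k\ge4$. We take $Q=\lat{-8}\oplus\lat{-4}\oplus Q_k$, and let
$\tau$ act by $-1$ on the first two summands. For $a=1$ and for $a=3$, the form
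$[-1/8]\oplus[-1/4]$ is the orthogonal sum of $[-a/8]$ and a cyclic form of
order $4$; indeed $[-a/8]$ is spanned by $(1,0)$ or $(1,1)$. The form of order
$4$ is mild. Put $v':=v+2^{k-3}a$, and consider
$$
A:=[-a/8]\oplus[v'/2^k]\subset D_Q,\qquad
H:=\{0,(4,2^{k-1})\}\subset A .
$$
Then $q$ vanishes on $H$, and $H^\perp$ consists of the pairs whose coordinates
have the same parity. The group $H^\perp/H$ has order $2^{k+1}$, and the element
$y':=(1,1)$ spans $[v/2^k]$ in it. The complement has order $2$. It is
generated by $x':=(2,2^{k-2}j)$, where $v'j\equiv a\bmod4$, and
$$
q(x')=-a/2+2^{k-4}\quad\text{in $\Q/2\Z$}.
$$
For one of the two values of $a$ this equals $u/2$, and then
$H^\perp/H\cong B$. Finally $\tau y'=(-1,1)$ is not congruent to $\pm y'$
modulo $H$. Hence $\tau$ and $-1$ generate $O(B)$, and we take
$E=\{1,\tau\}$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:moduli}~(1)}]
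The surfaces with $d_X=-3$ and $-4$ are defined over $\Q$~\cite{Schutt2}, so
let $d_X<-4$. Then $\mu_X=\{\pm1\}$. This group acts faithfully on $D_X$,
because $|D_X|>4$ and $\length(D_X)\le2$. By Proposition~\ref{prop:descent}, it
suffices to lift a complement of $\{\pm1\}$ in $O(D_X)$. Let $A_1,\dots,A_t$ be
the non-zero $p$-parts of $D_X$ for odd $p$. They are cyclic, since $m_X=1$.
Let $\eps_i:O(D_X)\to O(A_i)=\{\pm1\}$ be the projections.

\begin{step}
Let $d_X$ be odd and $t\le10$. Then $O(D_X)=\{\pm1\}^t$. As
$|d_X|\equiv3\bmod4$, we may assume that $r:=|A_t|\equiv3\bmod4$. By $(F1)$,
$A_t$ is the odd part of $D_{\lat{2\delta r}}$ for some sign $\delta$. The
group $\Gamma:=\ker\eps_t$ is a complement of $\{\pm1\}$. Put
$$
P:=L[A_1]\oplus\dots\oplus L[A_{t-1}]\oplus\lat{2\delta r}\oplus\lat{-4\delta}.
$$
Let $\Gamma$ act on $L[A_i]$ by the scalar $\eps_i$, trivially on
$\lat{2\delta r}$, and on $\lat{-4\delta}$ by $\eps_1\cdots\eps_{t-1}$. The odd
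part of $D_P$ is $D_X$. The $2$-parts of the discriminant forms of the summands
are mild, and their characters have trivial product. The signature of $P$ is
$(1,2t-1)$. If $t\le9$, then $\rank(P)\le18$. If $t=10$, the $2$-part of $D_P$
has order $8^9\cdot2\cdot4=2^{30}$. In both cases
Proposition~\ref{prop:lift} shows that $\Gamma$ lifts.
\end{step}

\begin{step}
Let $d_X$ be even and $t\le7$. Then $T_X(1/2)$ is an odd integral lattice, and
so it is diagonalizable over $\Z_2$ with a unit on the diagonal. Hence the
$2$-part of $D_X$ is a form $B$ as in Lemma~\ref{lem:two}. With $E$ and $Q$
from that lemma, put
$$
\widetilde\Gamma:=\{\pm1\}^t\times E,\qquad
P:=L[A_1]\oplus\dots\oplus L[A_t]\oplus Q\oplus\lat{-4}.
$$
Let $\widetilde\Gamma$ act on $L[A_i]$ by $\eps_i$ and on $Q$ through $E$. Let
it act on $\lat{-4}$ by the product of the characters of the mild forms coming
from the other summands. Then $(L1)$ and $(L2)$ hold, and
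$\rank(P)\le2t+5\le19$. So $\widetilde\Gamma$ lifts. It is an elementary
abelian $2$-group with $\{\pm1\}\widetilde\Gamma=O(D_X)$, and therefore
contains a complement of $\{\pm1\}$. \qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Q}}]
If $X$ is defined over $\Q$, then $M_X=\Q$, and $\Cl(d_X)$ is killed by $2$
by~\eqref{eq:MQ}. If $d_X$ is in Table~1, then $M_X=\Q$ by~\eqref{eq:MQ}.
Moreover $t\le4$, because $|d_X|<3\cdot5\cdot7\cdot11\cdot13$. So
Theorem~\ref{thm:moduli}~(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:moduli}~(2)}]
Both assertions come from the following claim.

\begin{claim}\label{claim:eigen}
Assume that $m_X=1$, $d_X<-4$, and $X$ is defined over $M_X$. Then
$N_X\otimes\Z[1/2]$ has mutually orthogonal direct summands $N(p)$, indexed by
the odd primes $p$ dividing $d_X$, such that the discriminant form of $N(p)$ is
$(D_X)_p$.
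\end{claim}

To prove it, fix a model over $M_X$. Then $\Aut(\C/M_X)$ acts on $N_X$ through
a finite group $G$, and $G$ acts on $(D_X)_p$ by a character
$\chi_p:G\to\{\pm1\}$. Let $s$ be the id\`ele that equals $\sqrt{d_X}$ at the
places above $p$ and $1$ elsewhere. Then $s/\bar s$ is $-1$ at $p$ and $1$
elsewhere, so it preserves $\widehat T_X$. With $\sigma$ and $\eta$ as in
Proposition~\ref{prop:CM}, it follows that $\eta(T_X)=T_{X^\sigma}$. Hence
$X^\sigma\cong X$, and $\sigma$ fixes $M_X$. When we identify $X^\sigma$ with
$X$ by the model, $\eta$ becomes $\pm1$. Thus
$\chi_p(\sigma)\ne\chi_{p'}(\sigma)$ for every $p'\ne p$.

The characters $\chi_p$ are therefore distinct. Since their quotients have
order $2$, they remain distinct on a Sylow $2$-subgroup $G_2$ of $G$. The order
of $G_2$ is a unit in $\Z[1/2]$, so the $\chi_p$-eigenspace $N(p)$ of $G_2$ is
an orthogonal direct summand of $N_X\otimes\Z[1/2]$. Its discriminant form is
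the $\chi_p$-eigenspace in the odd part of $D_X$, which is $(D_X)_p$. This
proves Claim~\ref{claim:eigen}.

Each $N(p)$ is non-zero. Hence $t\le20$ if $X$ is defined over $M_X$.

Now take eleven distinct primes $p\equiv7\bmod8$, and for each of them the form
of order $p$ and signature $-2$. Their sum is cyclic of signature
$-22\equiv2$. By Lemma~\ref{lem:Nikulin}~(2), it is $D_{T_X}$ for a singular
$K3$ surface $X$. Here $d_X$ is odd and square-free, $m_X=1$, and each
$(D_X)_p$ has signature $2$. Assume that $X$ is defined over $M_X$. If $N(p)$
were negative definite of rank one, it would be $\lat{-p}$ or $\lat{-2p}$ over
$\Z[1/2]$. As $2$ is a square modulo $p$, its discriminant form would have
signature $-2$ by $(F2)$, which is false. At least ten of the $N(p)$ are
negative definite. So the sum of the ranks of the $N(p)$ is at least $21$, a
contradiction.
\end{proof}

\section{Prime divisors of the transcendental lattice}
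We first bound the primes in Theorem~\ref{thm:primes}.

\begin{proposition}\label{prop:bound}
Let $X$ be a singular $K3$ surface defined over $\Q$, and let $\ell\ge71$ be a
prime dividing $m_X$. Then $\ell\in\{79,83,97,101,103,107,109,113\}$.
\end{proposition}
\begin{proof}
Fix a model over $\Q$. Let $s\in(\OO_K\otimes\Z_\ell)^\times$, regarded as an
id\`ele with component $1$ away from $\ell$. By Proposition~\ref{prop:CM}, some
$\sigma$ acts on $\widehat T_X$ as $\eta s/\bar s$ with $\eta\in K^\times$.
This element preserves $\widehat T_X$, so it is a unit at every place. Hence
$\eta\in\OO_K^\times$. Let $u\in\OO_K\otimes\Z_\ell$ be the $\ell$-component of
$\eta s/\bar s$, and let $g$ be the action of $\sigma$ on $N_X$. Then $g$ has
finite order and fixes an ample class. Since $\ell$ divides $m_X$, the
$\ell$-torsion of $D_{T_X}$ is $\ell^{-1}T_X/T_X$. Therefore the action of $u$
on $T_X/\ell T_X$ is a subrepresentation of the action of $g$ on
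$N_X/\ell N_X$.

Assume that $\ell$ divides the discriminant $d_K$ of $K$. Take
$s=1+\sqrt{d_K}$. Then $u\equiv\pm(1+2\sqrt{d_K})\bmod\ell$, and
$\Z_\ell[u]=\OO_K\otimes\Z_\ell$. So $T_X\otimes\Z_\ell$ is free of rank one
over this ring, and the order of $u$ on $T_X/\ell T_X$ is divisible by $\ell$.
Then $\ell$ divides the order of $g$. This forces $\ell-1\le20$, a
contradiction.

Thus $\ell$ is unramified in $K$. The elements of norm one in $\OO_K/\ell$ form
a cyclic group of order $e=\ell\pm1$. By Hilbert's Theorem~90, we can choose $s$
so that $s/\bar s$ generates it. Let $n$ be the order of $u$ modulo $\ell$, and
put $w:=|\OO_K^\times|\in\{2,4,6\}$. Then $e$ is the least common multiple of
$n$ and $w$. The characteristic polynomial of $g$ is a product of cyclotomic
polynomials, one of which is $x-1$. Modulo $\ell$ it has a root of order $n$.
Hence $\varphi(n)\le19$, that is,
$$
n\le22\quad\text{or}\quad
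n\in\{24,26,27,28,30,32,34,36,38,40,42,48,54,60\}.
$$
Since $e\ge70$, the case $w=2$ is impossible. If $w=4$, then
$e\in\{76,84,108\}$. If $w=6$, then $e\in\{78,84,96,102,114,120\}$. The primes
of the form $e\pm1$ are those in the statement.
\end{proof}

We turn to the construction of the surfaces. Table~2 assigns to each odd prime
$\ell\le113$ other than $71$, $73$ and $89$ a discriminant $d_0$ of class number
one, the Legendre symbol $\kappa=(\frac{d_0}{\ell})$, and a divisor $n\ge3$ of
$\ell-\kappa$. Let $V$ be the form on $\F_\ell^2$ that is hyperbolic if
$\kappa=1$ and anisotropic if $\kappa=-1$. By $(F3)$,
\begin{equation}\label{eq:signV}
\sign(V)=2-2\kappa .
\end{equation}

\begin{lemma}\label{lem:cyclo}
For each entry of Table~{\rm 2}, there are a dihedral subgroup
$\Delta\subset O(V)$ of order $2n$ and an action of $\Delta$ on a negative
definite even lattice $L$ such that $D_L\cong V\oplus C$ equivariantly, where
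one of the following holds.
\begin{enumerate}
\item[(i)] The form $C$ has odd prime order $p$, and $\Delta$ acts trivially on
it.
\item[(ii)] The form $C$ is mild.
\end{enumerate}
The rank of $L$ is $12$ if $\ell=59$, and $\varphi(n)$ otherwise. If $n$ is a
power of an odd prime $p$, then {\rm(i)} holds with this $p$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a primitive $n$-th root of unity, $F:=\Q(\zeta)$, $F^+$ its
maximal real subfield, and $\mathfrak d$ the different of $F^+$. Let
$\mathfrak a$ be an integral ideal of $F^+$ such that
$\mathfrak a\mathfrak d^{-1}$ has a totally positive generator $\alpha$. Denote
by $L_n(\mathfrak a)$ the module $\Z[\zeta]$ with the pairing
$-\Tr_{F/\Q}(\alpha x\bar y)$. It is even and negative definite, and its dual is
$(\zeta-\zeta^{-1})^{-1}\mathfrak a^{-1}\Z[\zeta]$. Multiplication by $\zeta$
and complex conjugation $c$ act on it by isometries.

Since $\ell\equiv\kappa\bmod n$, the prime $\ell$ splits completely in $F^+$.
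A prime $\mathfrak l$ of $F^+$ above $\ell$ splits in $F$ if $\kappa=1$, and is
inert if $\kappa=-1$. If the $\ell$-part of $\mathfrak a$ is $\mathfrak l$, then
the $\ell$-part of the discriminant form is $\Z[\zeta]/\mathfrak l\Z[\zeta]$
with a multiple of the norm form. This is isomorphic to $V$. On it $\zeta$ acts
as a rotation of order $n$, and $\pm c$ act as reflections. We let $\Delta$ be
generated by $\zeta$ and $c$, unless another sign is specified.

For all our $n$, the field $F$ has class number
one~\cite[Theorem~11.1]{Washington}. Hence the narrow Hilbert class field of
$F^+$ is contained in $F$. It is $F^+$ if $n$ is a prime power, because
$F/F^+$ is then ramified at a finite place. Otherwise it is $F$.

Let $n$ be a prime power. Then $L:=L_n(\mathfrak l)$ is defined, and $C$ is
isomorphic to $\Z[\zeta]/(\zeta-\zeta^{-1})$ as a $\Z[\zeta]$-module. If $n$ is
a power of an odd prime $p$, then $C$ has order $p$ and $\zeta$ acts trivially
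on it. Replacing $c$ by $-c$ if necessary, we obtain (i). If $n$ is a power of
$2$, then $C\cong\Z[\zeta]/(1-\zeta)^2$ is a group $\{0,\xi,x,x+\xi\}$ of
exponent $2$, whose only non-trivial proper submodule is $\{0,\xi\}$. So
$\Delta$ fixes $\xi$, and $\zeta$ interchanges $x$ and $x+\xi$. The invariance
of $b$ gives $b(\xi,\xi)=0$, whence $b(x,\xi)=1/2$ by non-degeneracy. The
invariance of $q$ then gives $q(\xi)=1$. Thus (ii) holds.

Let $n=20$ or $28$. Then $\zeta-\zeta^{-1}$ is a unit, and an ideal of $F^+$
has a totally positive generator exactly when its Artin symbol in
$\Gal(F/F^+)=\{\pm1\}$ is trivial. The ideal $\mathfrak d$ is generated by
$\Psi'(\theta)$, where $\Psi$ is the minimal polynomial of
$\theta=\zeta+\zeta^{-1}$. This generator is negative at exactly $\varphi(n)/4$
real places. So the symbol of $\mathfrak d$ is $1$ for $n=20$, and $-1$ for
$n=28$. The symbol of $\mathfrak l$ is $\kappa$. For $\ell=61$ and $\ell=83$ we
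can therefore take $L=L_n(\mathfrak l)$, with $C=0$.

It remains to treat $\ell=59$, where $n=20$ and $\kappa=-1$. The prime
$\mathfrak p$ of $F^+$ above $2$ has residue field $\F_4$ and is inert in $F$.
Hence $L':=L_{20}(\mathfrak l\mathfrak p)$ is defined, with discriminant group
$V\oplus\F_{16}$. The lattice $L'':=L_5((2))$ has discriminant group
$\Z/5\Z\oplus\F_{16}$. We identify each of the two $2$-parts with $\F_{16}$ by
means of a generator fixed by $c$. In both cases $c$ then acts as
$x\mapsto x^4$, and
$$
q(x)=\Tr_{\F_4/\F_2}(\gamma x^5)\in\Z/2\Z
$$
for some $\gamma\in\F_4^\times$. Multiplying the generators by elements of
$\F_4^\times$, we arrange that $\gamma=1$. On the first copy of $\F_{16}$,
$\zeta$ acts as an element of order $5$. We let $\zeta$ act on $L''$ as the
fifth root of unity that reduces to this element. We let the reflection of
$\Delta$ act on $L''$ as $\pm c$, with the sign that makes it trivial on
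$\Z/5\Z$. The diagonal of $\F_{16}\oplus\F_{16}$ is now $\Delta$-stable, and
$q$ vanishes on it. The corresponding overlattice $L$ of $L'\oplus L''$ has
rank $12$ and satisfies (i) with $p=5$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:primes}}]
The condition on $\ell$ is necessary by Proposition~\ref{prop:bound}. The prime
$2$ occurs for the Fermat quartic, whose transcendental lattice is
$\lat8\oplus\lat8$ (see~\cite[Chapter~3]{Huybrechts}). For the odd primes it is
enough to prove the following.

\begin{claim}\label{claim:exist}
Let $\ell$ and $d_0$ be as in Table~2, and let $T_0$ be the positive definite
even lattice of rank $2$ and determinant $-d_0$. Then the singular $K3$ surface
$X$ with $T_X=T_0(\ell)$ is defined over $\Q$.
\end{claim}

We have $M_X=\Q$ by~\eqref{eq:MQ}. Moreover $D_X=D_0\oplus V$, where $D_0$ has
order $|d_0|$. By~\eqref{eq:signV}, the signature of $D_0$ is
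$-20+2\kappa\equiv-2\kappa$. If $d_0$ is odd, then $|d_0|$ is a prime congruent
to $3$ modulo $4$, and $D_0$ is the odd part of $D_{\lat{2\kappa d_0}}$ by
$(F1)$ and $(F2)$. If $d_0=-4$, then $D_0=[-\kappa/2]\oplus[-\kappa/2]$. In all
cases $O(D_0)=\{1,\iota\}$, where $\iota$ is $-1$ or the interchange of the
summands. So $O(D_X)=O(D_0)\times O(V)$ has order $4(\ell-\kappa)$.

The group $\mu_X$ has order $w=6$ for $d_0=-3$, $w=4$ for $d_0=-4$, and $w=2$
otherwise. It acts faithfully on $V$ by rotations. With $\Delta$, $L$ and $C$
from Lemma~\ref{lem:cyclo}, put
$$
\Gamma:=\begin{cases}
O(D_0)\times\Delta&\text{if $n$ is odd,}\\
\{1\}\times\Delta&\text{if $n$ is even.}
\end{cases}
$$
If $n$ is odd, Table~2 shows that $\ell-\kappa=wn$ and $\gcd(w,n)=1$. If $n$ is
even, it shows that $d_0$ is odd, $\ell-\kappa=wn/2$ and $\gcd(w/2,n)=1$. In
the latter case, the subgroup of $\mu_X$ acting trivially on $D_0$ has order
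$w/2$. In both cases it follows that $\mu_X\cap\Gamma=\{1\}$ and
$w|\Gamma|=|O(D_X)|$. By Proposition~\ref{prop:descent}, we need only lift
$\Gamma$. We do this by giving a lattice $P$ as in
Proposition~\ref{prop:lift}. In each case $\Gamma$ acts on $L$ through
$\Delta$, and on the last summand of $P$ by the character
$\Gamma\to O(D_0)\cong\{\pm1\}$. Note that if $\Delta$ acts trivially on $C$,
then $C\oplus(-C)$ has the reduction $0$, given by the diagonal.

Let $d_0$ be odd and $\rank(L)\le16$. We take
$$
P:=L\oplus M\oplus\lat{2\kappa d_0}.
$$
In case (i) of Lemma~\ref{lem:cyclo}, $M$ is the lattice $L[-C]$ of
Lemma~\ref{lem:odd}, with trivial action. In case (ii), $M$ is $\lat{-4}$, on
which $\Gamma$ acts by the character of the mild form $C$. The odd part $A$ of
$D_P$ is $V\oplus C\oplus(-C)\oplus D_0$ in case (i), and $V\oplus D_0$ in case
(ii). So $(L1)$ holds. The $2$-part satisfies $(L2)$, and $\rank(P)\le19$.

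In the remaining entries, $n$ is $19$ or $27$. Then $\rank(L)=18$, the order
$p$ of $C$ is $19$ or $3$, and
\begin{equation}\label{eq:signC}
\sign(-C)=18+\sign(V)\equiv2\kappa .
\end{equation}

Let $\ell=37$, $53$ or $113$. Then $d_0$ is odd and $\kappa=-1$. We take
$$
P:=L\oplus\lat{-2p}\oplus\lat{-2d_0},
$$
with trivial action on $\lat{-2p}$. By $(F1)$, $(F2)$ and~\eqref{eq:signC}, the
odd part of $D_{\lat{-2p}}$ is $-C$. So the odd part of $D_P$ satisfies $(L1)$.
The $2$-part has order $4$ and trivial action, and $P$ has signature $(1,19)$.
Hence $(L2)$ and $(L3)$ hold.

Finally let $\ell=107$ or $109$, so that $d_0=-4$ and $p=3$. We take
$$
P:=L\oplus\lat{-12\kappa}\oplus\lat{4\kappa},
$$
with trivial action on $\lat{-12\kappa}$. Its signature is $(1,19)$. The
$2$-part of $D_{\lat{-12\kappa}}$ is $[-3\kappa/4]$. Its $3$-part thus has
signature $-\kappa+3\kappa=2\kappa$, and is $-C$ by~\eqref{eq:signC}. The
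$2$-part of $D_P$ is $[-3\kappa/4]\oplus[\kappa/4]$. By~\eqref{eq:swap}, it has
$D_0$ as a reduction, with the required action of $\iota$. So $(L1)$ holds with
$A=D_P$, and there are no forms $C_i$. This proves Claim~\ref{claim:exist} and
the theorem.
\end{proof}

\bigskip
\begin{center}
Table 1. The known discriminants $d$ with $\Cl(d)$ killed by $2$
(see~\cite{Cox, Kani})
\par\bigskip
\begin{tabular}{|c|p{7.6cm}|c|}\hline
$|\Cl(d)|$ & $-d$ & surfaces\\ \hline\hline
$1$ & 3, 4, 7, 8, 11, 12, 16, 19, 27, 28, 43, 67, 163 & $13$\\ \hline
$2$ & 15, 20, 24, 32, 35, 36, 40, 48, 51, 52, 60, 64, 72, 75, 88, 91, 99, 100,
112, 115, 123, 147, 148, 187, 232, 235, 267, 403, 427 & $58$\\ \hline
$4$ & 84, 96, 120, 132, 160, 168, 180, 192, 195, 228, 240, 280, 288, 312, 315,
340, 352, 372, 408, 435, 448, 483, 520, 532, 555, 595, 627, 708, 715, 760, 795,
928, 1012, 1435 & $136$\\ \hline
$8$ & 420, 480, 660, 672, 840, 960, 1092, 1120, 1155, 1248, 1320, 1380, 1428,
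1540, 1632, 1848, 1995, 2080, 3003, 3040, 3315 & $168$\\ \hline
$16$ & 3360, 5280, 5460, 7392 & $64$\\ \hline
\end{tabular}
\end{center}

\bigskip
\begin{center}
Table 2. Data for the odd primes in Theorem~\ref{thm:primes}
\par\bigskip
\begin{tabular}{|r|r|r|r||r|r|r|r|}\hline
$\ell$ & $d_0$ & $\kappa$ & $n$ & $\ell$ & $d_0$ & $\kappa$ & $n$\\
\hline\hline
$3$  & $-19$ & $-1$ & $4$  & $47$  & $-3$  & $-1$ & $16$\\ \hline
$5$  & $-19$ & $1$  & $4$  & $53$  & $-19$ & $-1$ & $27$\\ \hline
$7$  & $-19$ & $1$  & $3$  & $59$  & $-3$  & $-1$ & $20$\\ \hline
$11$ & $-3$  & $-1$ & $4$  & $61$  & $-3$  & $1$  & $20$\\ \hline
$13$ & $-3$  & $1$  & $4$  & $67$  & $-3$  & $1$  & $11$\\ \hline
$17$ & $-19$ & $1$  & $16$ & $79$  & $-3$  & $1$  & $13$\\ \hline
$19$ & $-67$ & $1$  & $9$  & $83$  & $-3$  & $-1$ & $28$\\ \hline
$23$ & $-3$  & $-1$ & $8$  & $97$  & $-3$  & $1$  & $32$\\ \hline
$29$ & $-3$  & $-1$ & $5$  & $101$ & $-3$  & $-1$ & $17$\\ \hline
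$31$ & $-3$  & $1$  & $5$  & $103$ & $-3$  & $1$  & $17$\\ \hline
$37$ & $-19$ & $-1$ & $19$ & $107$ & $-4$  & $-1$ & $27$\\ \hline
$41$ & $-3$  & $-1$ & $7$  & $109$ & $-4$  & $1$  & $27$\\ \hline
$43$ & $-3$  & $1$  & $7$  & $113$ & $-3$  & $-1$ & $19$\\ \hline
\end{tabular}
\end{center}

\end{document}
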